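\documentclass[11pt,a4paper]{amsart}

\usepackage{amsfonts,amssymb,amsmath,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}{Definition}
\theoremstyle{remark}\newtheorem{example}{Example}

\newcommand{\ep}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\cov}{\mathsf C}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\Pf}{\operatorname{Pf}}

\begin{document}

\title{The periodic graphs whose Ising critical temperature is given by an algebraic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a planar doubly periodic graph, the critical temperature of the Ising model solves a polynomial equation in the variables $\tanh(\beta J_e)$. We determine all periodic graphs, in any dimension, for which such an equation exists for every period: they are the graphs that exclude a minor, or equivalently, the planar ones with finite pieces attached along at most three vertices. In particular, there is no such equation for the square lattice with diagonals, nor for the cubic lattice with couplings of period two in one direction. The proof computes exactly how the critical surface leaves the planar locus when crossings are switched on.
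\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Given a finite graph with coupling constants $J_e>0$, the Ising model at inverse temperature $\beta$ gives to $\sigma\in\{\pm1\}^V$ a probability proportional to $\exp(\beta\sum_{e=\{u,v\}}J_e\sigma_u\sigma_v)$. We write $x_e=\tanh(\beta J_e)$ and call these numbers the \emph{weights}. On the square lattice, with horizontal weight $h$ and vertical weight $v$, the phase transition takes place on the curve $h+v+hv=1$ \cite{Ons}. Cimasoni and Duminil-Copin \cite[Theorem 1.1]{CDC} proved that this is a general phenomenon in the plane. On any non-degenerate planar doubly periodic graph (non-degenerate means that the faces are discs), the critical point solves
\begin{equation}\label{eq:CDC}
\sum_{\gamma\in\mathcal E_0}\prod_{e\in\gamma}x_e=\sum_{\gamma\in\mathcal E_1}\prod_{e\in\gamma}x_e,
\end{equation}
where $\mathcal E_0$ and $\mathcal E_1$ consist of the even subgraphs of the toric quotient with trivial and non-trivial homology modulo $2$, respectively.

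Closed formulas have also been proposed for graphs that are not planar, such as the cubic lattice \cite{Ros} and the square lattice with diagonals \cite{Zan}, and have been tested numerically \cite{Fis,NBJ}. The methods leading to \eqref{eq:CDC} break down on these graphs, but this does not tell us whether some other polynomial equation holds. The purpose of this article is to decide for which periodic graphs the critical temperature is an algebraic function of the couplings.

\subsection{The critical surface}

A \emph{periodic graph} is a connected locally finite simple graph $\G$ on which a lattice $\Lambda\simeq\Z^d$, $d\ge2$, acts freely with finitely many orbits. Let $E$ be the set of orbits of edges. For $x\in(0,1)^E$, denote by $\langle\cdot\rangle$ the infinite-volume state with free boundary conditions, and set
\[
\D(\G,\Lambda)=\Big\{x\in(0,1)^E\;:\;\sum_{z}\langle\sigma_v\sigma_z\rangle<\infty\text{ for every vertex }v\Big\}.
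\]
By sharpness of the phase transition (\cite{ABF}, see also the proof of \cite[Theorem 4.4]{CDC}), the point $(\tanh(\beta J_e))_e$ belongs to this set exactly when $\beta<\beta_c$. The boundary $\Sigma(\G,\Lambda)$ of $\D(\G,\Lambda)$ in $(0,1)^E$ is the set of critical weights. We call it the \emph{critical surface}, and say that it is \emph{algebraic} if some non-zero real polynomial vanishes on it.

A finite piece attached along three vertices can be summed out, whether it is planar or not. To account for this, call \emph{core} a set $U$ of vertices, invariant under a sublattice of finite index, such that each component of $\G\setminus U$ is finite and has at most three neighbours. Its \emph{torso} is the graph on $U$ in which two vertices are joined if they are adjacent in $\G$ or are neighbours of the same component. We say that $\G$ is \emph{essentially planar} if $d=2$ and the torso of some core is a non-degenerate planar doubly periodic graph.

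\subsection{Statement of the result}

\begin{theorem}\label{thm:main}
For a periodic graph $\G$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\Sigma(\G,\Lambda')$ is algebraic for every sublattice $\Lambda'\subset\Lambda$ of finite index;
\item[(ii)] some finite graph is not a minor of $\G$;
\item[(iii)] $\G$ is essentially planar.
\end{enumerate}
\end{theorem}

Thus \eqref{eq:CDC}, up to summing out finite pieces, accounts for every graph on which polynomial criticality equations hold for all periods.

The obstruction is explicit, and appears in two graphs with $\Lambda=\Z^2$. The graph $\X$ of \emph{crossed chains} has vertex set $\Z^2\times\{0,1\}$, horizontal edges of weight $h$ in the lower layer, vertical edges of weight $v$ in the upper layer, and a rung of weight $r$ between the layers at each site. It is trivalent, and reduces to the square lattice at $r=1$. The graph $\K$ is the square lattice with both diagonals in every face. Its horizontal, vertical and two diagonal couplings are $J_1,\dots,J_4$, and we use the coordinates $y_i=e^{-2\beta J_i}$, which are rational in the weights. For $s\in(0,1)$, let $s^*=(1-s)/(1+s)$, $\theta=2\arctan s$, and
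\begin{equation}\label{eq:kappa}
\kappa(s)=1+\frac2\pi\bigg[(1+ss^*)\Big(\frac{s^*\,\theta}{(1-s^*)^2}+\frac{s\,(\frac\pi2-\theta)}{(1-s)^2}\Big)-\frac{s+s^*}{(1-s)(1-s^*)}\bigg].
\end{equation}

\begin{theorem}\label{thm:slope}
Let $s\in(0,1)$.
\begin{enumerate}
\item[(a)] The critical surface of $\X$ accumulates at $(s,s^*,1)$. As $(h,v,r)$ tends to this point along the surface,
\[
\frac{h+v+hv-1}{2hv(1-r^2)}\longrightarrow\kappa(s).
\]
\item[(b)] The critical surface of $\K$ accumulates at $y=(s,s^*,1,1)$. As $y$ tends to this point along the surface,
\[
\frac{(y_1+y_2)y_3y_4+y_1y_2-1}{y_1y_2(1-y_3^2)(1-y_4^2)}\longrightarrow\kappa(s).
\]
\end{enumerate}
\end{theorem}

Here is an outline of the argument. On a torus, both models are eight-vertex models, and their partition functions are combinations of four Grassmann integrals. We show that one of these must have complex zeros, or large complex fluctuations, near any critical point (Proposition~\ref{prop:zeros}). A convergent expansion with two momentum scales then excludes this outside a thin wedge around an explicit hypersurface (Theorem~\ref{thm:regular}). This gives Theorem~\ref{thm:slope}, and since $\kappa$ is a transcendental function, the critical surface of $\X$ is not algebraic. Finally, every periodic graph that is not essentially planar contains a periodic subdivision of $\X$ (Proposition~\ref{prop:graph}).

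Several ingredients are classical. The eight-vertex description of $\K$, and the idea of expanding around its free-fermion approximation, go back to Fan and Wu \cite{FW69,FW70}. The Grassmann representation is Samuel's \cite{Sam}, and the expansion is of the type introduced in \cite{GK,Les}. The full multiscale method was applied to weakly non-planar Ising models in \cite{GGM,AGG}, where scaling limits of energy correlations are obtained at a critical point depending analytically on the perturbation. We need only two scales, and we locate the point where the susceptibility diverges. The equivalence of (ii) and (iii) is close to results of Thomassen \cite{Tho92} and of Esperet, Giocanti and Legrand-Duchesne \cite{EGL} on quasi-transitive graphs; we prove it directly because we need the crossings to be periodic.

Other obstructions to solving non-planar Ising models are known. Istrail \cite{Ist} proved NP-hardness for non-planar lattices with couplings of both signs, and the recent preprints \cite{Tu,LLQS} show that the free energy of the cubic lattice does not satisfy differential equations of various types. These results do not concern the location of the transition.

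\subsection{A corollary}

On familiar lattices, the period needed in Theorem~\ref{thm:main} is small.

\begin{corollary}\label{cor}
The critical surface is not algebraic for $\X$, for $\K$ and for the bilayer $\Z^2\times\{0,1\}$, all with $\Lambda=\Z^2$. The same holds for the cubic lattice $\Z^3$ with $\Lambda=\Z\times\Z\times2\Z$.
\end{corollary}

These are statements about the critical temperature as a function of the couplings. We do not treat $\Z^3$ with fully translation invariant couplings, and we prove nothing about the arithmetic nature of its isotropic critical temperature.

\subsection{Some examples}

\begin{example}
No periodic graph with $d\ge3$ satisfies (i). Neither does a film $\Z^2\times\{1,\dots,n\}$ with $n\ge2$.
\end{example}

\begin{example}
Glue a copy of $K_6$ onto each face of the triangular lattice. The resulting graph is not planar, but it is essentially planar, so its critical surfaces are algebraic.
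\end{example}

\begin{example}\label{ex:nnn}
On $\K$, take $\beta J_1=\beta J_2=K_1$ and $\beta J_3=\beta J_4=K_2$. Since $\kappa(\sqrt2-1)=(1+\sqrt2)(1-2/\pi)$, the critical line satisfies
\[
\sinh(2K_1)=1-4K_2+\frac{16}{\pi}K_2^2+o(K_2^2)\qquad\text{as }K_2\to0 .
\]
Consequently, no non-zero polynomial in $\tanh K_1,\tanh K_2$ with algebraic coefficients vanishes on it.
\end{example}

\subsection*{Organization of the article}
Section 2 introduces the eight-vertex model and a necessary condition for criticality. Section 3 contains the fermionic expansion. The statements above are proved in Section 4.

\section{The eight-vertex representation}

We use without comment the Griffiths inequalities and the basic properties of the random-cluster representation \cite{Gri}. The letters $c,C$ denote positive constants that may change from line to line.

Let $B_n(v)$ be the ball of radius $n$ for the graph distance, and let $\varphi_n(v)=\sum_b\langle\sigma_v\sigma_b\rangle_{B_n(v)}$, where $b$ ranges over the vertices at distance $n$ from $v$. The Simon--Lieb inequality \cite{Sim,Lie} states that, on any finite graph that coincides with $\G$ around $B_n(v)$, and for $z\notin B_n(v)$,
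\begin{equation}\label{eq:SL}
\langle\sigma_v\sigma_z\rangle\le\sum_b\langle\sigma_v\sigma_b\rangle_{B_n(v)}\langle\sigma_b\sigma_z\rangle .
\end{equation}

\begin{lemma}\label{lem:open}
For $x\in[0,1)^E$, the sums $\sum_z\langle\sigma_v\sigma_z\rangle$ are all finite if and only if, for every $v$, there is $n$ with $\varphi_n(v)<1$. This condition is open in $[0,1)^E$, and is preserved when the weights decrease.
\end{lemma}

\begin{proof}
If the sums are finite, then $\varphi_n(v)\to0$. Conversely, sum \eqref{eq:SL} over $z$, and use that there are finitely many orbits. Each $\varphi_n(v)$ is continuous and increasing in $x$.
\end{proof}

For $u\in\Z^2\setminus\{0\}$, let $\Gamma=\Z u+\Z u^\perp$. The torus $\mathbb T_u=\Z^2/\Gamma$ has $N=|u|^2$ sites; we always take $|u|$ large. Number the half-edges at each site $1,2,3,4$ for east, north, west, south. An \emph{eight-vertex weight} is a point $w=((w_{ij})_{i<j},w_\times)\in\C^7$. It assigns to an even subgraph of $\mathbb T_u$ the product, over the sites, of $1$ if no half-edge is used, $w_{ij}$ if exactly $i$ and $j$ are used, and $w_\times$ if all four are used. Let $Z_\alpha$ be the total weight of the even subgraphs with homology class $\alpha\in\Gamma/2\Gamma$. For each of the four characters $\lambda\colon\Gamma\to\{\pm1\}$, set
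\[
Q^\lambda(w)=Z_0-\sum_{\alpha\neq0}\lambda(\alpha)Z_\alpha .
\]
Let $W$ be the antisymmetric $4\times4$ matrix with entries $w_{ij}$ above the diagonal, and let
\[
\Delta=w_\times-\Pf W,\qquad \Pf W=w_{12}w_{34}-w_{13}w_{24}+w_{14}w_{23}.
\]

An even subgraph of $\X/\Gamma$ is determined by its projection to $\mathbb T_u$: a rung is used exactly at the sites where the projection has degree two and turns. The high-temperature expansion on $\X$ is therefore the eight-vertex model with
\[
w_{13}=h,\quad w_{24}=v,\quad w_{12}=w_{34}=w_{14}=w_{23}=r\sqrt{hv},\quad w_\times=hv,\quad \Delta=2hv(1-r^2).
\]
On $\K$, draw the domain walls on the dual of the square lattice. They form the eight-vertex model with
\begin{gather*}
w_{13}=y_2y_3y_4,\quad w_{24}=y_1y_3y_4,\quad w_{12}=w_{34}=y_3\sqrt{y_1y_2},\quad w_{14}=w_{23}=y_4\sqrt{y_1y_2},\\
w_\times=y_1y_2,\quad \Delta=y_1y_2(1-y_3^2)(1-y_4^2).
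\end{gather*}
We denote by $w^s$ the weight of $\X$ at $(h,v,r)=(s,s^*,1)$. It is also the weight of $\K$ at $y=(s^*,s,1,1)$.

Set $\ep_\lambda=1$ in the case of $\X$. In the case of $\K$, set $\ep_1=1$ and $\ep_\lambda=-1$ for $\lambda\ne1$. Let $\delta_u=\max_\lambda|Q^\lambda/Q^1-\ep_\lambda|$, with $\delta_u=\infty$ if $Q^1=0$.

\begin{lemma}\label{lem:torus}
Consider the Ising model on $\X$ or on $\K$.
\begin{enumerate}
\item[(i)] If $x\in\D$, then $\delta_u\le e^{-c|u|}$ for $|u|$ large, uniformly over all weights $x'\le x$. In the case of $\X$, moreover, $Q^1>0$ for $|u|$ large.
\item[(ii)] If $x\notin\D$, then $\delta_u\ge|u|^{-C}$ for infinitely many $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a character $a$ of $\Gamma$, let $Z^a$ be the Ising partition function on the torus with the boundary condition $\sigma_{z+\gamma}=a(\gamma)\sigma_z$. Up to a common positive factor, $Z^a=\sum_\alpha a(\alpha)Z_\alpha$ for $\X$, while for $\K$ it is the $Z_\alpha$ with $\alpha$ Poincar\'e dual to $a$. In both cases $(Q^\lambda)_\lambda$ is proportional to the image of $(Z^a)_a$ under a fixed invertible matrix. This matrix sends $(1,1,1,1)$ to a multiple of $(\ep_\lambda)_\lambda$, and the multiple is positive for $\X$. It is thus enough to prove the bounds for $\max_a(1-Z^a/Z^1)$ instead of $\delta_u$. Now, $1-Z^a/Z^1$ is the probability, for the random-cluster measure on the torus, that some closed open path has a class $\gamma$ with $a(\gamma)=-1$.

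(i) This event requires a connection over a distance at least $c|u|$. Fix $n$ with $\max_v\varphi_n(v)<1$, and iterate \eqref{eq:SL} in a ball of radius $c|u|$ whose boundary is contracted to a single vertex. Comparison between boundary conditions and a union bound give the claim.

(ii) There is a vertex $v$ with $\varphi_n(v)\ge1$ for all $n$. Hence $\langle\sigma_v\sigma_b\rangle_{B_n(v)}\ge cn^{-2}$ for some $b$ at distance $n$. As $b$ is equal or adjacent to a translate $v+u_0$, we get $\langle\sigma_v\sigma_{v+u_0}\rangle_{B_{n+1}(v)}\ge cn^{-2}$ with $cn\le|u_0|\le Cn$. Let $u=Mu_0$, where the integer $M$ is independent of $n$ and so large that $B_{n+1}(v)$ embeds in the torus. By the FKG inequality, the $M$ translates of this connection by multiples of $u_0$ all occur with probability at least $(cn^{-2})^M$. They form a closed path of class $u$, and we choose $a$ with $a(u)=-1$.
\end{proof}

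\begin{definition}
A real weight $w$ is \emph{regular} if it has a neighbourhood $\mathcal O$ in $\C^7$ with the following property. For all large $|u|$ and all $\lambda$, we have $Q^\lambda=A^\lambda\exp(g^\lambda)$ on $\mathcal O$, where $A^\lambda$ is a non-zero real number, and $g^\lambda$ is holomorphic, real at real points, and bounded by $CN$ with $C$ independent of $u$.
\end{definition}

\begin{proposition}\label{prop:zeros}
The eight-vertex weight of a critical point of $\X$ or $\K$ is not regular.
\end{proposition}

\begin{proof}
Assume that it is regular. Fix the couplings $J$ and let $\beta$ vary. The weight is a holomorphic function of $\beta$ with values in $\mathcal O$ on a small disc $\Omega$ centred at $\beta_c$. Let $I\subset\Omega$ be a compact real interval to the left of $\beta_c$. By Lemma~\ref{lem:torus}(i), $\ep_\lambda Q^\lambda/Q^1=1+O(e^{-c|u|})$ on $I$. So $\ep_\lambda A^\lambda/A^1>0$, and the holomorphic function
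\[
f=\log(\ep_\lambda A^\lambda/A^1)+g^\lambda-g^1
\]
is $O(e^{-c|u|})$ on $I$. Its oscillation on $\Omega$ is $O(N)$, so $|f|\le CN$ on $\Omega$. Let $\omega>0$ be the harmonic measure of $I$ seen from $\beta_c$ in $\Omega\setminus I$. The two-constants theorem gives $|f(\beta_c)|\le CNe^{-c\omega|u|}$. Thus $\delta_u$ is exponentially small at $\beta_c$, which contradicts Lemma~\ref{lem:torus}(ii).
\end{proof}

\section{Relation to fermions and consequences}

Fix $s\in(0,1)$, and define
\[
m(w)=1-w_{13}-w_{24}-w_\times+\kappa(s)\Delta .
\]
The goal of this section is the following statement.

\begin{theorem}\label{thm:regular}
For every $\eta>0$, there is a neighbourhood $\mathcal U$ of $w^s$ in $\R^7$ such that every $w\in\mathcal U$ with $|m(w)|\ge\eta|\Delta|>0$ is regular. Furthermore, there are signs $\tau_u$, independent of $w$, such that $Q^1(w)$ has the sign of $\tau_u\,m(w)$ for each such $w$ and all large $|u|$.
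\end{theorem}

Given an antisymmetric matrix $\cov$ indexed by a finite set $X$, the \emph{Gaussian Grassmann integral} with covariance $\cov$ is the linear form with $\int\psi_{x_1}\cdots\psi_{x_n}\,d\nu_\cov=\Pf(\cov(x_i,x_j))$. Integrating with covariance $\cov+\cov'$ amounts to substituting $\phi+\psi$ for the variable, and integrating $\psi$ and $\phi$ with covariances $\cov$ and $\cov'$.

Fix a character $\lambda$. Take generators $\psi_1(z),\dots,\psi_4(z)$ for $z$ in a fundamental domain of $\Gamma$, and extend them by $\psi(z+\gamma)=\lambda(\gamma)\psi(z)$. A $4\times4$ matrix function $\widehat\cov$ on $[-\pi,\pi]^2$ with $\widehat\cov(-k)^T=-\widehat\cov(k)$ is the \emph{symbol} of the covariance
\begin{equation}\label{eq:symbol}
\cov(z,z')=\frac1N\sum_{k}e^{ik\cdot(z-z')}\widehat\cov(k),
\end{equation}
the sum being over the $N$ momenta with $e^{ik\cdot\gamma}=\lambda(\gamma)$ for all $\gamma\in\Gamma$. Let $B$ be the covariance whose symbol has the non-zero entries
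\[
\widehat B_{13}=-e^{ik_1},\quad \widehat B_{31}=e^{-ik_1},\quad \widehat B_{24}=-e^{ik_2},\quad \widehat B_{42}=e^{-ik_2}.
\]
It pairs the two halves of each edge. For an antisymmetric $4\times4$ matrix $W$, write $W(\psi)=\sum_z\sum_{i<j}w_{ij}\psi_i(z)\psi_j(z)$, and write $F(\psi)=\sum_z\psi_1(z)\psi_2(z)\psi_3(z)\psi_4(z)$.

\begin{lemma}\label{lem:grass}
We have $Q^\lambda(w)=\int\exp\big(W(\psi)+\Delta F(\psi)\big)\,d\nu_B$.
\end{lemma}

\begin{proof}
The exponential is the product over the sites of $1+\sum_{i<j}w_{ij}\psi_i\psi_j+w_\times\psi_1\psi_2\psi_3\psi_4$. The monomials with non-zero integral correspond to even subgraphs, and we must find their signs. Reading the quartic term as $(\psi_1\psi_2)(\psi_3\psi_4)$ splits the subgraph into disjoint simple loops, and the sign factorizes over these.

Orient a loop, and write the monomial at each site as $\pm\psi_{\rm in}\psi_{\rm out}$. The integral is then $-1$ times the product of these signs and of the covariances $B({\rm out},{\rm in})$ along the edges. Apart from the factor $\lambda$ of the class of the loop, an edge contributes $-1$ if it is run east or north, and $+1$ otherwise. Combine this with the sign of the site at its end. The result is $-1$ exactly when the loop turns there from east to south or from south to east. Hence a loop of class $\gamma$ and turning number $n$ contributes $-(-1)^n\lambda(\gamma)$.

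A simple loop has $n=\pm1$ if it is contractible, and $n=0$ otherwise. Disjoint non-contractible simple loops on a torus are parallel and primitive, so their number is odd if and only if the total class $\alpha\in\Gamma/2\Gamma$ is non-zero. The sign is therefore $1$ if $\alpha=0$, and $-\lambda(\alpha)$ otherwise.
\end{proof}

Let $K(k)=\widehat B(k)+W$ and $P(k)=\det K(k)$. Since $B^{-1}=-B$ and $\det\widehat B=1$, the usual rule for Gaussian integrals reads
\begin{equation}\label{eq:gauss}
\int f\,e^{W(\psi)}d\nu_B=Y^\lambda(W)\int f\,d\nu_{\cov},\qquad \widehat\cov=-K^{-1},\qquad Y^\lambda(W)^2=\prod_kP(k),
\end{equation}
whenever the product is non-zero. Here $Y^\lambda(W)=\int e^{W(\psi)}d\nu_B$ is a real polynomial in $W$. For real $W$, put $p=w_{12}w_{34}$, $q=w_{14}w_{23}$, $U_1=w_{13}-e^{ik_1}$ and $U_2=w_{24}-e^{ik_2}$. Expanding the determinant gives
\begin{equation}\label{eq:P}
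P(k)=(p+q)^2+|U_1U_2|^2-2p\operatorname{Re}(\overline{U_1}U_2)-2q\operatorname{Re}(U_1U_2).
\end{equation}
In particular $P$ is even, and $P(0)=\mu(W)^2$, where
\[
\mu(W)=-\Pf K(0)=1-w_{13}-w_{24}-\Pf W .
\]
Until the end of the section, we write $h=s$ and $v=s^*$, so that $h+v+hv=1$. At $W=W^s$, we have $p=q=hv$ and $\mu=0$, and \eqref{eq:P} becomes
\begin{equation}\label{eq:Pc}
P=2(\sa s_1+\sbb s_2),\qquad s_i=1-\cos k_i,\quad \sa=h(1-v^2)=(1-v)^2,\quad \sbb=v(1-h^2)=(1-h)^2 .
\end{equation}

\begin{lemma}\label{lem:symbol}
For real $W$ in a ball around $W^s$, we have $P(k)\ge c(|k|^2+\mu^2)$. Moreover, the derivatives of order $j\le3$ of $K^{-1}$ in $k$ are bounded by $C(|k|+|\mu|)^{-1-j}$.
\end{lemma}

\begin{proof}
The function $P(k)-P(0)$ is even, and is close in $C^2$ to \eqref{eq:Pc}. This gives the first bound. The adjugate of the antisymmetric matrix $K(0)$ is divisible by its Pfaffian, so the adjugate of $K(k)$ is $O(|k|+|\mu|)$. This gives the case $j=0$. The other cases follow from $\partial(K^{-1})=-K^{-1}(\partial K)K^{-1}$.
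\end{proof}

Let $[f]=(2\pi)^{-2}\int_{[-\pi,\pi]^2}f\,dk$. By the lemma, the real antisymmetric matrix $S=-[K^{-1}]$ is well defined at $W=W^s$.

\begin{lemma}\label{lem:kappa}
We have $\kappa(s)=1+S_{13}+S_{24}-\sum_{i<j}w^s_{ij}S_{ij}$.
\end{lemma}

\begin{proof}
Differentiating $\log\det K$ shows that $S_{ij}=\frac12[\partial_{w_{ij}}P/P]$. Regard $P$ as a function of the independent variables $w_{13},w_{24},p,q$. The right-hand side of the statement is then $1+\frac12[\mathcal LP/P]$, where
\[
\mathcal L=(1-h)\partial_{w_{13}}+(1-v)\partial_{w_{24}}-2(p\partial_p+q\partial_q).
\]
Put $T=1-\cos k_1\cos k_2$. From \eqref{eq:P} and $h+v+hv=1$, we find at $W^s$ that
\begin{gather*}
\partial_{w_{13}}P=2(1+v^2)s_1-4vT,\qquad \partial_{w_{24}}P=2(1+h^2)s_2-4hT,\\
(p\partial_p+q\partial_q)P=4hv\,(T-vs_1-hs_2).
\end{gather*}
As $2(1-h)(1+v^2)+8hv^2=4v(1+hv)$, and likewise with $h$ and $v$ exchanged, we obtain
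\begin{equation}\label{eq:LP}
\frac{\mathcal LP}{2P}=\frac{(1+hv)(vs_1+hs_2)-(h+v)T}{\sa s_1+\sbb s_2}.
\end{equation}
For a continuous function $f$, integrating over $k_2$ and substituting $t=\cos(k_1/2)$ gives
\[
\Big[\frac{s_1f(\cos k_1)}{\sa s_1+\sbb s_2}\Big]=\frac{2}{\pi\sqrt\sa}\int_0^1\frac{f(2t^2-1)\,dt}{\sqrt{\sa+\sbb-\sa t^2}} .
\]
For $f=1$ this equals $2\theta/(\pi\sa)$, because $\sqrt{\sa/\sbb}=2h/(1-h^2)=\tan\theta$. By symmetry, the integral with numerator $s_2$ equals $(\pi-2\theta)/(\pi\sbb)$. Finally, $T=s_1+s_2\cos k_1$ and $[\cos k_1]=0$, so the integral with numerator $T$ is obtained by taking $f(\xi)=1-\sa\xi/\sbb$. It equals
\[
\frac{2}{\pi\sbb\sqrt\sa}\int_0^1\frac{\sa+\sbb-2\sa t^2}{\sqrt{\sa+\sbb-\sa t^2}}\,dt=\frac{2}{\pi\sqrt{\sa\sbb}},
\]
since $t\sqrt{\sa+\sbb-\sa t^2}$ is a primitive of the integrand. Inserting the three values in \eqref{eq:LP} gives \eqref{eq:kappa}.
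\end{proof}

We now recall the standard estimate on fermionic effective potentials \cite{GK,Les,SW}, with a proof to fix the constants. For an even element $V=\sum_{A\subset X}V_A\psi_A$ without constant term and for $\xi>0$, let
\[
\|V\|_\xi=\max_{x\in X}\sum_{A\ni x}|V_A|\,\xi^{|A|}.
\]
Say that $\cov$ is of \emph{type} $(\gamma,\ell)$ if $\max_x\sum_y|\cov(x,y)|\le\ell$, and $\cov(x,y)=\langle f_x,g_y\rangle$ for some vectors of norm at most $\gamma$ in a Hilbert space.

\begin{lemma}\label{lem:tree}
Let $\cov$ be of type $(\gamma,\ell)$, and assume that $\delta:=8\ell\gamma^{-2}\|V\|_{\xi+2\gamma}\le\frac12$. Then
\[
\int e^{V(\phi+\psi)}d\nu_\cov(\psi)=\exp\big(E+V'(\phi)\big),
\]
where $|E|\le2|X|\,\|V\|_{\xi+2\gamma}$, and $V'$ is even without constant term. It differs from the non-constant part of $\int V(\phi+\psi)\,d\nu_\cov(\psi)$ by at most $2\delta\|V\|_{\xi+2\gamma}$ in the norm $\|\cdot\|_\xi$. Both $E$ and $V'$ are holomorphic in $V$, and they are real when $V$ and $\cov$ are real.
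\end{lemma}

\begin{proof}
We use the tree formula for cumulants (see \cite{AR}, and \cite{GGM} for the Pfaffian form). It expresses the term of order $n$ in $V$ of the logarithm as $1/n!$ times a signed sum over the following data: monomials $A_1,\dots,A_n$ of $V$; a tree on $\{1,\dots,n\}$; for each edge $ij$ of the tree, a generator $x\in A_i$ and a generator $y\in A_j$, no generator of a monomial being used twice; and a choice of the generators that are kept as $\phi$. The summand is the product of the coefficients $V_{A_i}$, of the factors $\cov(x,y)$ along the tree, of the $\phi$'s, and of an average of the Pfaffian of $(t_{ij}\cov(x,y))$ over the remaining generators $x\in A_i$, $y\in A_j$. The average is for a probability measure on positive semi-definite matrices $t$ with unit diagonal.

By Gram's inequality and $\Pf^2=\det$, such a Pfaffian of order $j$ is at most $\gamma^j$. Consider a monomial of degree $a$ placed at a vertex of degree $d_i$ of the tree. The choices made in it have total weight at most
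\[
d_i!\binom a{d_i}(\xi+\gamma)^{a-d_i}\le d_i!\,\gamma^{-d_i}(\xi+2\gamma)^a .
\]
To bound the norm, root the tree at a monomial containing a prescribed $\phi_x$, which costs a factor $n$, and sum over the monomials starting from the leaves. Each edge gives a factor $\ell$. By Cayley's formula, for $n\ge2$,
\[
\sum_{\rm trees}\prod_id_i!=(n-2)!\sum_{d_1+\dots+d_n=2n-2}\prod_id_i=(n-2)!\binom{3n-3}{n-2}\le(n-2)!\,8^{n-1}.
\]
The non-constant part of the term of order $n$ thus has norm at most $\delta^{n-1}\|V\|_{\xi+2\gamma}$. Its constant part obeys the same bound with an extra factor $|X|$. So the series converges, and its exponential equals the integral by analytic continuation along $tV$, $|t|\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
We first choose a small number $\rho$ depending on $\eta$, then $\mathcal U$ depending on $\rho$, and finally $|u|$ large depending on $w$. Constants denoted by $C$ depend only on $s$, and those denoted by $C_\rho$ also depend on $\rho$. Put $\epsilon=|w-w^s|$, and note that $|\Delta|\le C\epsilon$.

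\smallbreak
\noindent{\em \textsc{Step 1.} Shifting the quadratic part.}
For an antisymmetric $4\times4$ matrix $M$, let $M^\sharp$ be the antisymmetric matrix with $M^\sharp_{ij}=\partial\Pf M/\partial M_{ij}$ for $i<j$. For instance, $M^\sharp_{12}=M_{34}$ and $M^\sharp_{13}=-M_{24}$. By Wick's rule, if a covariance has $\cov(z,z)=M$ for all $z$, then
\begin{equation}\label{eq:wick}
\int F(\phi+\psi)\,d\nu_\cov(\psi)=F(\phi)+M^\sharp(\phi)+\text{constant}.
\end{equation}
Set $W'=W+\Delta S^\sharp$ and $\mu=\mu(W')$. We have $\Pf W'=\Pf W+\Delta\sum_{i<j}w_{ij}S_{ij}+O(\Delta^2)$, so Lemma~\ref{lem:kappa} gives $\mu=m(w)+O(\epsilon|\Delta|)$. If $\mathcal U$ is small, then $\mu$ has the sign of $m(w)$, and
\begin{equation}\label{eq:mass}
\eta|\Delta|/2\le|\mu|\le\rho .
\end{equation}
Let $\mathcal O$ be the complex ball of radius $\Delta^2$ around $w$. For $\tilde w\in\mathcal O$, Lemma~\ref{lem:grass} and \eqref{eq:gauss} give
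\[
Q^\lambda(\tilde w)=Y^\lambda(W')\int e^{V}d\nu_\cov,\qquad V=\Delta\big(F(\psi)-S^\sharp(\psi)\big)+\widetilde V,
\]
where $\cov$ is the covariance associated with $W'$. The term $\widetilde V$ is a sum of quadratic and quartic monomials at single sites, with coefficients that are $O(\Delta^2)$ and holomorphic in $\tilde w$. By Lemma~\ref{lem:symbol}, the real number $A^\lambda:=Y^\lambda(W')$ is not zero.

\smallbreak
\noindent{\em \textsc{Step 2.} Splitting the covariance.}
Let $\chi$ be a smooth radial function with values in $[0,1]$, equal to $1$ for $|k|\le1$ and to $0$ for $|k|\ge2$. Write $\cov=\cov_>+\cov_<$, where $\widehat\cov_<(k)=\chi(k/\rho)\widehat\cov(k)$. We claim that, for $|u|$ large,
\begin{equation}\label{eq:types}
\cov_>\text{ is of type }(C,C_\rho),\qquad \cov_<\text{ is of type }(C\sqrt\rho,\;C/|\mu|).
\end{equation}
The polar decomposition shows that a covariance of the form \eqref{eq:symbol} admits a Gram representation with $\gamma^2=N^{-1}\sum_k\|\widehat\cov(k)\|$. This Riemann sum converges as $|u|\to\infty$. By Lemma~\ref{lem:symbol}, its limit is at most $C$ for $\cov_>$, and at most $C\rho$ for $\cov_<$.

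By Poisson summation, one may take for $\ell$ a constant times the $\ell^1(\Z^2)$ norm of the Fourier coefficients of the symbol. For $\cov_>$ this is at most $C_\rho$. For $\cov_<$, write $\chi(k/\rho)$ as a sum of cutoffs $\chi(k/t)-\chi(2k/t)$ at the dyadic scales $t=\rho,\rho/2,\dots$, together with a last cutoff $\chi(k/t)$ with $|\mu|\le t<2|\mu|$. By Lemma~\ref{lem:symbol} and three integrations by parts, the piece at scale $t$ has Fourier coefficients bounded by $Ct(1+t|z|)^{-3}$. Its $\ell^1$ norm is at most $C/t$, and summing over $t$ proves \eqref{eq:types}.

\smallbreak
\noindent{\em \textsc{Step 3.} Large momenta.}
Apply Lemma~\ref{lem:tree} to $\cov_>$ and $V$ with $\xi=1$. This is allowed for $\mathcal U$ small, since $\delta\le C_\rho|\Delta|$. With $M=\cov_>(z,z)$, formula \eqref{eq:wick} gives
\[
V'=\Delta\big(F(\phi)+(M-S)^\sharp(\phi)\big)+V'',\qquad\|V''\|_1\le C_\rho\Delta^2 .
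\]
As $|u|\to\infty$, the matrix $M$ tends to $[\widehat\cov_>]$. Replacing $W'$ by $W^s$ changes this integral by at most $C_\rho\epsilon$, and removing the cutoff afterwards changes it by at most $C\rho$. Therefore $\|M-S\|\le C\rho+C_\rho\epsilon$ for $|u|$ large.

\smallbreak
\noindent{\em \textsc{Step 4.} Small momenta.}
Let $\gamma=C\sqrt\rho$ be as in \eqref{eq:types}, with $\rho$ so small that $3\gamma\le1$. All monomials of $V'$ have degree at least two, so
\[
\|V'\|_{3\gamma}\le C|\Delta|\gamma^4+|\Delta|(C\rho+C_\rho\epsilon)\gamma^2+C_\rho\Delta^2\gamma^2\le|\Delta|\gamma^2(C\rho+C_\rho\epsilon).
\]
By \eqref{eq:mass} and \eqref{eq:types}, the parameter of Lemma~\ref{lem:tree} for $\cov_<$, $V'$ and $\xi=\gamma$ satisfies
\[
\delta\le\frac{|\Delta|}{|\mu|}(C\rho+C_\rho\epsilon)\le\frac{C\rho+C_\rho\epsilon}{\eta}.
\]
This is at most $\frac12$ for our choices of $\rho$ and $\mathcal U$. Applying the lemma and setting the external variables to zero, we obtain $\int e^Vd\nu_\cov=\exp(g^\lambda)$, where $g^\lambda$ is the sum of the two constants $E$. It is holomorphic on $\mathcal O$, real at real points, and $O(N)$. So $w$ is regular.

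\smallbreak
\noindent{\em \textsc{Step 5.} The sign.}
For $\lambda=1$, we have $Y^1(W)^2=\mu(W)^2\prod_{k\ne0}P(k)$, and the product is positive on the ball of Lemma~\ref{lem:symbol}. By analyticity, $Y^1(W)=\tau_u\,\mu(W)\prod_{k\neq0}P(k)^{1/2}$ on this ball, for some sign $\tau_u$. Since $g^1(w)$ is real, $Q^1(w)$ has the sign of $Y^1(W')$, that is, of $\tau_u\,m(w)$.
\end{proof}

\section{The critical surface}

\begin{proof}[Proof of Theorem~\ref{thm:slope}]
In both models $\Delta>0$, and the quotient in the statement is $(w_{13}+w_{24}+w_\times-1)/\Delta=\kappa(s)-m(w)/\Delta$. By Proposition~\ref{prop:zeros} and Theorem~\ref{thm:regular}, $m(w)/\Delta$ tends to $0$ as $w$ tends to $w^s$ along critical points. This gives both limits; for (b), note that $\kappa(s^*)=\kappa(s)$.

It remains to find critical points near the planar locus. For $\X$, consider the points $x^\pm=((1\pm\ep)s,(1\pm\ep)s^*,r)$, with $\ep$ small and $1-r$ much smaller. Theorem~\ref{thm:regular} applies to both with $\eta=1$, and the two values of $m$ have opposite signs. So the two values of $Q^1$ have opposite signs for $|u|$ large, and by Lemma~\ref{lem:torus}(i) the points cannot both lie in $\D$. The point $x^-$ does lie in $\D$, by comparison with the subcritical square lattice obtained at $r=1$. Hence the segment $[x^-,x^+]$ contains a critical point.

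For $\K$, consider $y^\pm=((1\pm\ep)s,(1\pm\ep)s^*,t,t)$. At $t=1$ this is the square lattice, which is subcritical at $y^+$ and supercritical at $y^-$. For $t$ close to $1$, Lemma~\ref{lem:open} shows that $y^+$ is still in $\D$ and that $y^-$ is not. We conclude in the same way.
\end{proof}

We shall use the Tarski--Seidenberg theorem \cite{BCR}: a set defined from semialgebraic sets by a first-order formula is semialgebraic. Say that $(\G,\Lambda)$ \emph{contains} $\X$ if $\G$ has a $\Lambda$-invariant subgraph whose components are subdivisions of $\X$, permuted transitively by $\Lambda$, with the stabilizer of each component acting as the translation group of $\X$.

\begin{lemma}\label{lem:semi}
The surface $\Sigma(\G,\Lambda)$ is algebraic if and only if $\D(\G,\Lambda)$ is semialgebraic. If this is the case and $(\G,\Lambda)$ contains $\X$, then $\D(\X,\Z^2)$ is semialgebraic.
\end{lemma}

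\begin{proof}
The boundary of a semialgebraic set lies in an algebraic hypersurface. Conversely, suppose that $\Sigma$ lies in a hypersurface $\mathcal Z$. Then $\D\setminus\mathcal Z$ is a union of components of $(0,1)^E\setminus\mathcal Z$, so it is semialgebraic. By Lemma~\ref{lem:open}, $\D$ is the set of $x\in(0,1)^E$ such that $x\le x'$ for some $x'\in\D\setminus\mathcal Z$, and is semialgebraic too.

By Lemma~\ref{lem:open} again, the subcritical set of an invariant subgraph is the projection of $\D(\G,\Lambda)$ to the corresponding coordinates. Summing over the inner spins of a path replaces it by one edge, whose weight is the product of the weights. This preserves the other correlations. It also preserves finiteness of the susceptibility, because $\langle\sigma_u\sigma_z\rangle\ge\langle\sigma_u\sigma_{u'}\rangle\langle\sigma_{u'}\sigma_z\rangle$ allows us to move the endpoints by a bounded distance. So $\D(\X,\Z^2)$ is the image of $\D(\G,\Lambda)$ under a polynomial map.
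\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Suppose that the critical surface of $\X$ or $\K$ is algebraic. By Lemma~\ref{lem:semi}, it is then semialgebraic. Theorem~\ref{thm:slope} defines the graph of $\kappa$ from this surface by a first-order formula, so $\kappa$ is an algebraic function on some interval. But $\kappa(s)=f_1(s)+f_2(s)\arctan s$, where $f_1$ is a rational function and
\[
f_2(s)=\frac4\pi(1+ss^*)\Big(\frac{s^*}{(1-s^*)^2}-\frac{s}{(1-s)^2}\Big)
\]
is a rational function that vanishes in $(0,1)$ only when $s=s^*$. This is impossible, since $\arctan$ has infinitely many branches.

The bilayer contains $\X$. So does $\Z^3$ with $\Lambda=\Z\times\Z\times2\Z$: keep the edges in the first direction in the even layers, those in the second direction in the odd layers, and the edges between layers $2j$ and $2j+1$. Lemma~\ref{lem:semi} concludes.
\end{proof}

In Example~\ref{ex:nnn}, the critical value of $e^{-2K_1}$ tends to $\sqrt2-1$ as $K_2\to0$, by Lemma~\ref{lem:open}. Theorem~\ref{thm:slope}(b) then reads $e^{-4K_2}-\sinh(2K_1)\sim8(1-2/\pi)K_2^2$, which is the stated expansion. If the critical line satisfied an equation with algebraic coefficients, the argument above, run over the real algebraic numbers, would show that $\kappa(\sqrt2-1)$ is algebraic. It is not, since $\pi$ is transcendental.

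\medbreak

We now come to general graphs. Place the vertices of a periodic graph in $\R^d$ equivariantly, with $\Lambda$ acting as a lattice of translations. Distances are Euclidean from now on.

\begin{lemma}\label{lem:coarse}
For every periodic graph, there is $R$ with the following property. Let $T$ be a set of at most three vertices, and consider a curve between two vertices at distance more than $R$ from $T$. Then these vertices are joined by a path that avoids $T$ and stays within distance $R$ of the curve.
\end{lemma}

\begin{proof}
By periodicity and connectedness, there is $R_1$ such that any curve between two vertices can be followed by a path within distance $R_1$. Cover the $2R_1$-neighbourhood of $T$ by at most three disjoint closed balls of bounded radius, merging balls that meet. Reroute the curve along their boundary spheres, which are connected since $d\ge2$, and follow the new curve by a path.
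\end{proof}

In particular, removing at most three vertices leaves exactly one infinite component, and the other components have uniformly bounded size.

We need two results from graph theory. The first is the two paths theorem of Seymour \cite{Sey} and Thomassen \cite{Tho80}. Let $a,b,a',b'$ be distinct vertices of a finite graph that does not contain disjoint paths from $a$ to $b$ and from $a'$ to $b'$. Then there are sets of vertices, each avoiding $a,b,a',b'$ and having at most three neighbours, whose removal leaves a planar graph. The second is due to Babai \cite{Bab}. A locally finite, $3$-connected, one-ended, quasi-transitive planar graph is the graph of a locally finite tiling of the Euclidean or hyperbolic plane by bounded discs, on which its automorphisms act by isometries.

\begin{proposition}\label{prop:graph}
If $\G$ is not essentially planar, then $(\G,\Lambda')$ contains $\X$ for some sublattice $\Lambda'$ of finite index.
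\end{proposition}

\begin{proof}
The proof has four steps.

\smallbreak
\noindent{\em \textsc{Step 1.} Some core has a $4$-connected torso.}
By Lemma~\ref{lem:coarse}, we can choose a sublattice $\Lambda_0$ of finite index so sparse that, for every finite connected set with at most three neighbours, the union of the set and its neighbours is disjoint from its non-trivial $\Lambda_0$-translates. Let $U$ be a minimal $\Lambda_0$-invariant core, and let $H$ be its torso, which is a periodic graph.

Suppose that $H\setminus T$ is disconnected for some $T$ with $|T|\le3$. By Lemma~\ref{lem:coarse}, it has a finite component $A$. Let $\widetilde A$ be the union of $A$ and of the components of $\G\setminus U$ adjacent to $A$. It is finite and connected in $\G$, and its neighbours lie in $T$. By the choice of $\Lambda_0$, removing all translates of $A$ from $U$ gives a smaller core, a contradiction.

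The graph $H$ is also one-ended, being periodic with $d\ge2$. If it were planar, Babai's theorem would make $\Lambda_0$ a discrete cocompact group of isometries of the Euclidean or hyperbolic plane. As $\Lambda_0$ is abelian, the plane would be Euclidean, we would have $d=2$, and a subgroup of finite index would act by translations. Then $\G$ would be essentially planar. So $H$ is not planar, and therefore has a finite non-planar subgraph $H_0$.

\smallbreak
\noindent{\em \textsc{Step 2.} One crossing.}
Choose coordinates in which $\Lambda_0=\Z^d$ and the origin is a vertex of $H$. Let $R$ be given by Lemma~\ref{lem:coarse} for $H$, and let $n$ be a large integer. For $i=1,2$, choose a path $A_i$ from $ne_i$ to $2ne_i$ within distance $R$ of the segment between these points, and set $A_i'=A_i-3ne_i$. We call these four paths the \emph{arms}. Let $H_n$ be the subgraph of $H$ induced by the arms and the cube $(-1.4n,1.4n)^d$, with each arm contracted to a single vertex.

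We claim that $H_n$ contains disjoint paths from $A_1'$ to $A_1$ and from $A_2'$ to $A_2$. Otherwise, as $H_0\subset H_n$ is not planar, the two paths theorem provides a set $A$ that avoids the arms, has a set $T$ of at most three neighbours, and contains a vertex $y$ of $H_0$. Let $T_0\subset T$ consist of the elements that are not arms, and choose an arm not in $T$.

By Step 1, there is an infinite simple path from $y$ in $H\setminus T_0$. After a number of steps bounded independently of $n$, it reaches a vertex $y'$ at distance more than $R$ from $T_0$. For $n$ large, the chosen arm contains a vertex $y''$ with $1.1n\le|y''|\le1.3n$ at distance more than $R$ from $T_0$. By Lemma~\ref{lem:coarse}, $y'$ is joined to $y''$ by a path that avoids $T_0$ and stays within distance $R$ of the segment $[y',y'']$. This path lies in the cube and misses the other three arms. So $y$ is connected to an arm in $H_n\setminus T$, which is absurd.

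\smallbreak
\noindent{\em \textsc{Step 3.} Periodic crossings.}
Let $\Lambda'=3n\Z^d$. Translate the $i$-th path of Step 2 by the multiples of $3ne_i$, and join consecutive translates along the translate of $A_i$ that they share. This produces a bi-infinite path $L_i$. The $\Lambda'$-translates of the cube are disjoint, and only the four arms meet the cube among the translates of $A_1$ and $A_2$. Hence the distinct $\Lambda'$-translates of $L_1$ and $L_2$ are disjoint.

By Lemma~\ref{lem:coarse}, there is a path from $L_1$ to $L_2$ inside $(-1.45n,1.45n)^d$. Take a shortest one as a rung. No other translate of $L_1$ or $L_2$ enters this larger cube, and the translates of this cube are still disjoint. The translates of $L_1$, $L_2$ and of the rung thus form a subgraph $M$ showing that $(H,\Lambda')$ contains $\X$.

\smallbreak
\noindent{\em \textsc{Step 4.} Back to $\G$.}
Assign to each edge of $M$ that is not in $\G$, equivariantly, a component of $\G\setminus U$ adjacent to both its ends. As $M$ has no triangle, the edges assigned to one component have a common end. Contracting the component onto this vertex creates them. So $M$ is obtained from an invariant subgraph of $\G$ by contracting disjoint finite connected sets. Since the degrees in $M$ are at most three, each of these sets can be pruned, equivariantly, to a path or a tripod. This gives an invariant subdivision of $M$ in $\G$.
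\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume first that (iii) fails. By Proposition~\ref{prop:graph}, some $(\G,\Lambda')$ contains $\X$. By Lemma~\ref{lem:semi} and Corollary~\ref{cor}, $\Sigma(\G,\Lambda')$ is not algebraic, so (i) fails. Contracting the horizontal and the vertical chains of $\X$ produces an infinite complete bipartite graph. Hence every finite graph is a minor of $\G$, and (ii) fails.

Now assume (iii), with core $U$ and planar torso $H$. Consider a model of $K_t$ as a minor of $\G$. If all its branch sets meet $U$, their traces on $U$ form a model of $K_t$ in $H$, so $t\le4$. Otherwise, one branch set lies in a component $A$ of $\G\setminus U$. All the others then meet $A$ or its neighbours, so $t\le|A|+3$. Since $|A|$ is bounded, (ii) holds.

It remains to prove (i). Passing to a smaller lattice only adds coordinates, and $\D(\G,\Lambda')$ is a linear section of the larger subcritical set. By Lemma~\ref{lem:semi}, we may therefore assume that $\Lambda'$ preserves $U$ and acts by translations on the plane graph $H$. Sum over the spins of a component $A$ of $\G\setminus U$. The result is a positive even function $f$ of at most three spins, so it is a constant times $\exp(\sum_{i<j}J_{ij}\sigma_i\sigma_j)$. For three spins,
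\[
e^{4J_{12}}=\frac{f(+,+,+)\,f(-,-,+)}{f(+,-,+)\,f(-,+,+)},
\]
and the case of two spins is similar. This is a rational function of $x$. It is larger than $1$, since two spins linked through $A$ are strictly positively correlated when the third one is fixed.

The marginal on $U$ is thus an Ising model on $H$, with weights $x'\in(0,1)^{E(H)/\Lambda'}$ that depend semialgebraically on $x$. As in the proof of Lemma~\ref{lem:semi}, $x\in\D(\G,\Lambda')$ if and only if $x'\in\D(H,\Lambda')$. The latter set is semialgebraic by \eqref{eq:CDC} and Lemma~\ref{lem:semi}. So is the former, and $\Sigma(\G,\Lambda')$ is algebraic.
\end{proof}

\end{document}
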